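\documentclass[reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}

\newcommand{\F}{\mathbb F}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\CA}{\mathcal A}
\newcommand{\PP}{\mathcal P}
\newcommand{\HF}{\operatorname{HF}}
\newcommand{\CF}{\operatorname{CF}}
\newcommand{\HQ}{\operatorname{HQ}}
\newcommand{\cf}{\operatorname{c}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\eq}{\mathrm{eq}}
\newcommand{\hh}{\mathrm h}
\newcommand{\qq}{\mathrm q}
\newcommand{\bx}{\bar x}
\newcommand{\by}{\bar y}
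\newcommand{\tM}{\tilde M}
\newcommand{\tH}{\tilde H}
\newcommand{\tK}{\tilde K}
\newcommand{\nat}{\natural}

\begin{document}

\title{Finite coverings and the Hofer--Zehnder conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
  Shelukhin's theorem on the Hofer--Zehnder conjecture, and its
  variant due to \c Cineli, Ginzburg and G\"urel, rest on an upper
  bound for the boundary depth. We prove the conjecture for a class of
  closed monotone symplectic manifolds on which, in general, no such
  bound exists. The class contains all monotone symplectic fibrations
  over surfaces of positive genus and all products of a monotone
  manifold with a torus. Neither non-degeneracy nor an excess of fixed
  points is needed: every Hamiltonian diffeomorphism of such a
  manifold has infinitely many contractible periodic orbits. The bound
  on the longest bar is replaced by an obstruction to the growth of
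  the shortest bar in finite coverings.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}

\subsection{Introduction}
The goal of this paper is to extend Shelukhin's theorem, in the form
proved in \cite{CGG}, to a class of monotone symplectic manifolds
where its main hypothesis, a bound on the boundary depth, is not
available.

By a theorem of Franks, \cite{Fr}, a Hamiltonian diffeomorphism of
$S^2$ with three or more fixed points has infinitely many periodic
points. Hofer and Zehnder, \cite[p.\ 263]{HZ}, conjectured that an
excess of fixed points has the same effect on every closed symplectic
manifold. Shelukhin, \cite{Sh}, proved this, with fixed points counted
homologically, for monotone manifolds with semi-simple even quantum
cohomology. His argument has two parts. Smith theory, based on
\cite{Se,ShZ}, shows that finite bars in the Floer barcode grow
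linearly under iteration unless new orbits appear. Semi-simplicity
gives a uniform bound on the longest finite bar, i.e., on the boundary
depth. \c Cineli, Ginzburg and G\"urel, \cite{CGG}, simplified the
first part by following the shortest bar.

The theorem has since been extended to semi-positive manifolds with
semi-simple quantum cohomology, \cite{AL}, and to toric manifolds,
\cite{BX}. These extensions again use semi-simplicity, possibly after
a deformation. Without it, Bai, Shelukhin, Wilkins and Xu,
\cite{BSWX}, obtain infinitely many periodic points from a
symplectically degenerate maximum, from a homologically visible orbit
in a non-torsion homology class, or from a minimal homological count
of fixed points on a manifold which is not uniruled. In addition, the
Conley conjecture, asserting that \emph{every} Hamiltonian
diffeomorphism has infinitely many periodic points, is known when no
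spherical class has both positive area and positive Chern number; see
\cite{Hi,Gi,GG:Rev}.

Products $\Sigma\times X$, where $\Sigma$ is a surface of positive
genus and $X$ is a Fano manifold, fall between these results. They are
uniruled, the area class of $\Sigma$ is nilpotent in their quantum
cohomology, and the boundary depth is unbounded on them; cf.\
\cite{Us:depth}. Infinitely many periodic points are known to exist
for generic maps, \cite{GG:generic}, and under additional dynamical
assumptions; see, e.g., \cite{BSWX,GG:hyp}. To the best of our
knowledge, the Hofer--Zehnder conjecture for arbitrary maps has been
open even on $\T^2\times S^2$. Here we prove it for all these products
and for many other manifolds.

\subsection{Main results}
Let $\varphi$ be a Hamiltonian diffeomorphism of a closed monotone
symplectic manifold $M$. Denote by $\PP_k(\varphi)$ the set of its
$k$-periodic points with contractible $k$-periodic orbits, and by
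$\beta(\varphi)$ its boundary depth over $\F_2$. Our starting point is
the following statement.

\begin{Theorem}[\cite{Sh}; \cite{CGG}, Thm.\ 1.1 and Cor.\ 1.2]
  \label{thm:old}
  Suppose that all iterates of $\varphi$ are non-degenerate, that the
  sequence $\beta\big(\varphi^{2^i}\big)$ is bounded, and that
  $|\PP_1(\varphi)|>\dim \mathrm H^*(M;\F_2)$. Then
  $|\PP_{2^i}(\varphi)|\to\infty$ as $i\to\infty$.
\end{Theorem}

We remove all three assumptions on $\varphi$ under a condition on the
coverings of $M$. Fix a Riemannian metric on $M$ and lift it to all
coverings. A set is \emph{displaceable} if a compactly supported
Hamiltonian isotopy moves it off its closure.

\begin{Definition}
  A closed symplectic manifold is \emph{virtually displaceable} if for
  every $r>0$ it has a finite covering in which all metric balls of
  radius $r$ are displaceable.
\end{Definition}

This property does not depend on the metric. Note that the balls need
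not be contractible.

\begin{Theorem}
  \label{thm:main}
  Let $M$ be closed, monotone and virtually displaceable. Then, for
  every Hamiltonian diffeomorphism $\varphi$ of $M$,
  \[
    \big|\PP_{2^i}(\varphi)\big|\to\infty\quad\text{as } i\to\infty.
  \]
\end{Theorem}

Here the sets $\PP_{2^i}(\varphi)$ are allowed to be infinite. The
main examples are as follows.

\begin{Corollary}
  \label{cor:main}
  The conclusion of Theorem \ref{thm:main} holds for a closed monotone
  symplectic manifold $M$ in each of the following cases.
  \begin{itemize}
  \item[\rm(a)] There is a submersion with symplectic fibers from $M$
    to a closed oriented surface of positive genus.
  \item[\rm(b)] $M$ is a product $P\times X$, or a flat symplectic
    $X$-bundle over $P$, where $\pi_1(P)$ is residually finite and the
    universal covering of $P$ is symplectomorphic to $\R^{2d}$,
    $d\geq 1$.
  \end{itemize}
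\end{Corollary}

Monotonicity is a condition on $\pi_2$ only. Hence in both cases it
simply means that the fiber is monotone, and nothing is required of
the dimension, the minimal Chern number or the quantum cohomology of
the fiber. Case (a) includes $\Sigma\times X$ for every closed
monotone $X$ and all symplectic $S^2$-bundles over $\Sigma$. In (b)
one can take as $P$ a torus with any linear symplectic form or, by
\cite{Mc}, a closed K\"ahler manifold of non-positive curvature with
residually finite fundamental group, e.g., a compact ball quotient. In
particular, the corollary applies to $\T^{2d}\times\CP^n$ for all
$d,n\geq1$.

Thus on these manifolds the Conley conjecture holds. As a consequence,
so does the Hofer--Zehnder conjecture, whether fixed points are
counted homologically or geometrically. We do not prove the
Hofer--Zehnder conjecture for all monotone manifolds; see Section
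\ref{sec:scope}.

Let us outline the proof. If no new orbits appear, then, as in
\cite{CGG}, the shortest bar doubles with every doubling of the
period. This happens simultaneously in all finite coverings. In a wide
action window, the Floer cohomology of a covering is therefore spanned
by cocycles of uniformly bounded diameter. The action of such a
cocycle can be raised by inserting a Hamiltonian $F$ supported in a
large ball. When the cocycle is squared, the gain in action doubles,
and the two copies of $F$ can be merged into one copy of $2F$. If the
ball is displaceable, removing $2^iF$ costs only a bounded amount of
action. As a result, the spectral invariants of the iterates would
grow faster than their own asymptotic rate.

Several ingredients have antecedents. The doubling of the shortest bar
is taken from \cite{CGG}, and the removal of $F$ is the argument of
Kislev and Shelukhin, \cite{KS}. The use of displaceable supports goes
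back to Entov and Polterovich, \cite{EP}. Comparison with bump
functions is central to Ginzburg's proof of the Conley conjecture,
\cite{Gi}, and iterations are combined with large finite coverings in
Viterbo's homogenization theory, \cite{Vi}. The new steps are the
localization of cocycles in coverings and the merging of the two
insertions (Lemmas \ref{lem:local} and \ref{lem:square}).

\section{Preliminaries}

\subsection{Conventions and notation}
\label{sec:conv}
We use the sign conventions of \cite{CGG} and refer to \cite{MS} for
the foundations. The manifold $(M^{2n},\omega)$ is closed, connected
and \emph{monotone}: $[\omega]=\lambda c_1(TM)\neq0$ on $\pi_2(M)$ for
some $\lambda>0$. We write $\langle\omega,\pi_2(M)\rangle=\lambda_0\Z$
with $\lambda_0>0$. All cohomology groups are over $\F_2$, all
periodic orbits are contractible, and all coverings are connected.

Let $K\colon S^1_k\times M\to\R$ be a Hamiltonian, where
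$S^1_k=\R/k\Z$. By its \emph{orbits} we mean its $k$-periodic
orbits. When regarded as $jk$-periodic, $K$ is denoted by
$K^{\nat j}$. The action of a capped orbit $\bx=(x,A)$ is
\[
  \CA(\bx)=-\int_A\omega+\int_{S^1_k}K_t(x(t))\,dt .
\]
The Floer differential $d$ increases the action, and so does the
continuation map from a Hamiltonian to a larger one. The Novikov
variable $\qq$ acts by recapping and raises the action by $\lambda_0$.

\subsubsection{Action windows}
A \emph{window} is an interval $I=(a,b]$; its length is denoted by
$|I|$. For a non-degenerate $K$, the group $\HF^I(K)$ is the
cohomology of
\[
  \CF^I(K)=\CF^{>a}(K)/\CF^{>b}(K).
\]
For an arbitrary $K$, it is the direct limit of $\HF^I(K')$ over
non-degenerate $K'<K$. When $a$ and $b$ are outside the action
spectrum, it can be computed from any sufficiently $C^0$-close
non-degenerate $K'$. The groups $\HF^{(a,\infty)}(K)$ are defined in
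the same way.

For $J=(a',b']$ with $a'\leq a$ and $b'\leq b$, there is a natural map
$\HF^I(K)\to\HF^J(K)$, which we write as $\xi\mapsto\xi|_J$. For
$a<b<c\leq\infty$, these maps fit into the exact sequence
\begin{equation}
  \label{eq:les}
  \cdots\to\HF^{(b,c]}(K)\to\HF^{(a,c]}(K)\to\HF^{(a,b]}(K)\to\cdots .
\end{equation}

\subsubsection{Local Floer cohomology}
\label{sec:local}
We need the following facts from \cite{GG:gap}. Suppose that $K$ has
finitely many orbits, and let $K'$ be a $C^2$-small non-degenerate
perturbation. Then every capped orbit of $K'$ is close to a capped
orbit $\bx$ of $K$. The orbits close to $\bx$ generate the local
complex $\CF(\bx)$, with cohomology $\HF(\bx)$. The Floer complex of
$K'$ in a small window around a critical value $s$ of $K$ is the
direct sum of the complexes $\CF(\bx)$ with $\CA(\bx)=s$. Hence, by
\eqref{eq:les},
\begin{equation}
  \label{eq:morse}
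  \dim\HF^I(K)\leq n^I(K):=\sum_{\CA(\bx)\in I}\dim\HF(\bx),
\end{equation}
with equality when $I$ contains at most one critical value. Moreover,
by \cite[Thm.\ 1.1]{GG:gap},
\begin{equation}
  \label{eq:persist}
  \dim\HF\big(\bx^2\big)=\dim\HF(\bx)
\end{equation}
whenever $-1$ is not a Floquet multiplier of $x$.

\subsubsection{Spectral invariants}
The total Floer cohomology is identified with the quantum cohomology
$\HQ(M)$. Let $\cf(K)$ be the supremum of all $a$ such that some class
in $\HF^{(a,\infty)}(K)$ represents the unit. The standard triangle
and continuity inequalities give
\begin{equation}
  \label{eq:spectral}
  \cf\big(K^{\nat2}\big)\geq2\cf(K)\quad\text{and}\quad
  \cf(K)\leq\int_{S^1_k}\max K_t\,dt .
\end{equation}
By the energy--capacity inequality (see \cite{EP,Us:sharp}), for every
displaceable open set $U$ there is a constant $C_U>0$ such that
\begin{equation}
  \label{eq:capacity}
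  \cf(-F)>-C_U
\end{equation}
for all functions $F\geq0$ supported in $U$. Here $F$ is viewed as a
one-periodic Hamiltonian.

\subsubsection{Coverings}
Let $\pi\colon\tM\to M$ be a finite covering and let $\tK$ be the lift
of $K$. The manifold $\tM$ is monotone, with the same $\lambda_0$. The
orbits of $\tK$ are exactly the lifts of the orbits of $K$. They have
the same actions, multipliers and local cohomology. Floer cylinders
and pairs of pants with contractible ends lift to $\tM$, and a lift is
determined by the lift of the output. Thus, sending a capped orbit to
the sum of its lifts, we obtain maps
\[
  \pi^*\colon\HF^I(K)\to\HF^I(\tK)
\]
which commute with \eqref{eq:les} and with the product described next.

\subsection{The pair-of-pants product and its equivariant version}
\label{sec:pants}
Let $S$ be the double covering of $\R\times S^1_k$ branched over
$(0,0)$, with two input ends over $s\ll0$ and one output end over
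$s\gg0$. Counting solutions of the Floer equation on $S$ for the
pull-back of $K_t\,dt$ gives the product
\[
  *\colon\HF^{(a,a+w]}(K)\otimes\HF^{(a,a+w]}(K)\to
  \HF^{(2a,2a+w]}\big(K^{\nat2}\big),\qquad 0<w\leq\infty.
\]
On total cohomology this is the quantum product. The time shift by $k$
induces an involution $\iota$ of $\HF^J(K^{\nat2})$, and the deck
transformation of $S$ shows that
\begin{equation}
  \label{eq:comm}
  \xi*\eta=\iota(\eta*\xi).
\end{equation}

Now let $K^{\nat2}$ be non-degenerate. We use the following results of
Seidel, \cite{Se}; see \cite[Sect.\ 2.2]{CGG} for the monotone
setting.
\begin{itemize}
\item[(E1)] The space $\CF(K^{\nat2})[\hh]$, where $|\hh|=1$, carries
  a $\qq$- and $\hh$-linear differential $d_{\eq}=d+\hh d_1+\cdots$ of
  degree one. It does not decrease the action, and $d_1$ induces
  $\id+\iota$ on cohomology. The action-preserving part of
  $d_{\eq}\by$ is $\hh(\by+\by')$, where $\by'$ is the time shift of
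  $\by$ by $k$.
\item[(E2)] There is an $\hh$-linear chain map
  \[
    \wp\colon\big(\CF(K)\otimes\CF(K)\big)[\hh]\to
    \CF\big(K^{\nat2}\big)[\hh]
  \]
  which does not decrease the action. The differential on its domain
  is $d+\hh(\id+\sigma)$, where $\sigma$ interchanges the factors.
\item[(E3)] For every capped orbit $\bx$ of $K$, we have
  $\wp(\bx\otimes\bx)=\hh^m\bx^2$ for some $m\geq 0$, up to terms of
  action greater than $2\CA(\bx)$; see \cite[Prop.\ 6.7]{Se}.
\end{itemize}

\section{The shortest bar in finite coverings}

\subsection{Key result}
Suppose that $K$ has finitely many orbits, possibly degenerate. Let
$\beta_{\min}(K)\in(0,\infty]$ be the largest $w$ such that
\eqref{eq:morse} is an equality for all bounded windows of length at
most $w$. This is the length of the shortest finite bar in the barcode
of $K$, although we use only the definition just given.

If $c-a\leq\beta_{\min}(K)$, a dimension count shows that the
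connecting map in \eqref{eq:les} vanishes. Thus we have a short exact
sequence
\begin{equation}
  \label{eq:ses}
  0\to\HF^{(b,c]}(K)\to\HF^{(a,c]}(K)\to\HF^{(a,b]}(K)\to0 .
\end{equation}

\begin{Proposition}
  \label{prop:double}
  Suppose that $K$ has finitely many orbits, that none of them has
  $-1$ as a multiplier, and that every orbit of $K^{\nat2}$ is the
  second iterate of an orbit of $K$. Then
  $\beta_{\min}(K^{\nat2})\geq2\beta_{\min}(K)$. Moreover, $\iota=\id$
  on $\HF^J(K^{\nat2})$ for every bounded window $J$ with
  $|J|\leq2\beta_{\min}(K)$.
\end{Proposition}

The inequality is proved in \cite{CGG} in the non-degenerate case and
outlined there in general. Since we need the degenerate case and the
assertion about $\iota$, we give a proof in Section \ref{sec:double}.

The main new result of the paper is that this growth cannot take place
in all coverings at once. It serves as a substitute for the bound on
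$\beta$.

\begin{Theorem}
  \label{thm:key}
  Let $M$ be closed, monotone and virtually displaceable. Let $H$ be a
  one-periodic Hamiltonian such that $H^{\nat k}$ has finitely many
  orbits for every $k=2^i$. Then there is no $w_0>0$ such that, for
  all finite coverings of $M$ and all $k=2^i$,
  \begin{itemize}
  \item[\rm(i)] $\beta_{\min}\big(\tH^{\nat k}\big)\geq kw_0$, and
  \item[\rm(ii)] $\iota=\id$ on $\HF^J\big(\tH^{\nat2k}\big)$ whenever
    $|J|\leq kw_0$.
  \end{itemize}
\end{Theorem}

The proof is given in Section \ref{sec:proof} and relies on three
lemmas established in Section \ref{sec:insert}.

\subsection{Proofs of Theorem \ref{thm:main} and Corollary
  \ref{cor:main}}

\begin{proof}[Proof of Theorem \ref{thm:main}]
  The sets $\PP_{2^i}(\varphi)$ increase with $i$. If the theorem
  fails, they are finite and stabilize. Replacing $\varphi$ by
  $\varphi^{2^l}$ with $l$ large, we may assume that they are all
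  equal to $\PP_1(\varphi)$. We may also assume that no multiplier
  other than $1$ is a root of unity whose order is a power of two.

  Let $H$ be a one-periodic Hamiltonian generating $\varphi$. Its
  action spectrum is a finite union of cosets of $\lambda_0\Z$. Let
  $w_0>0$ be the least distance between two distinct points of the
  spectrum. Every lift $\tH$ has the same spectrum, and so
  $\beta_{\min}(\tH)\geq w_0$. Proposition \ref{prop:double} applies
  to $\tH^{\nat k}$ for all $k=2^i$. By induction on $i$, conditions
  (i) and (ii) hold, which contradicts Theorem \ref{thm:key}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
  We first show that $M$ is virtually displaceable if it has a regular
  covering $\hat M$, with residually finite deck group $\Gamma$, in
  which all compact sets are displaceable.

  Given $r$, choose a compact set $Z\subset\hat M$ such that every
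  ball of radius $r$ lies in a translate of $Z$. Displace $Z$ by an
  isotopy supported in a relatively compact open set $U\supset
  Z$. Only finitely many $g\in\Gamma\setminus\{1\}$ satisfy
  $gU\cap U\neq\emptyset$. Pick a normal subgroup $\Gamma'$ of finite
  index containing none of them. Then every translate of $U$ embeds
  into $\hat M/\Gamma'$. Hence all balls of radius $r$ in
  $\hat M/\Gamma'$ are displaceable.

  In case (b), take $\hat M=\R^{2d}\times X$.

  In case (a), give the base $\Sigma$ a metric of constant curvature.
  Its universal covering, with the area form, is symplectomorphic to
  $\R^2$. Let $\hat M$ be a component of the induced covering of
  $M$. Its deck group is a subgroup of $\pi_1(\Sigma)$, and therefore
  residually finite. Let $(f,g)\colon\hat M\to\R^2$ be the projection,
  which is a proper map. Up to a constant factor, the Poisson bracket
  $\{f,g\}$ is the ratio of $df\wedge dg\wedge\omega^{n-1}$ to
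  $\omega^n$. Thus it descends to $M$, and it does not vanish because
  the fibers are symplectic.

  It follows that the Hamiltonian flow of $g$ preserves $g$ and
  changes $f$ monotonically, at a speed bounded from above and away
  from zero. This flow is complete and eventually displaces any given
  compact set. It remains to cut off $g$.
\end{proof}

\section{Inserting a non-negative Hamiltonian}
\label{sec:insert}

In this section, $K$ is a $k$-periodic Hamiltonian with $K_t\equiv0$
for $|t|\leq1/4$. Fix a smooth function $\rho\geq0$ of integral one,
supported in $(-1/4,1/4)$. We regard $\rho$ as a function with a
single bump on each of the circles $S^1_k$. For a smooth function
$F\geq0$ on $M$, set $K_F=K+\rho(t)F$ and let
\[
  \kappa_F\colon\HF^I(K)\to\HF^I(K_F)
\]
be the continuation map.

It is important to distinguish $(K^{\nat2})_{2F}$ from
$(K_F)^{\nat2}$. If $K$ generates $\psi$ and $F$ generates $\phi$,
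then, up to conjugation, the former generates $\phi^2\psi^2$ and the
latter $(\phi\psi)^2$. We will use only the former.

We need one instance of the standard construction of Floer-theoretic
operations. Let $S$ be a punctured sphere with cylindrical ends, one
of which is an output and the rest are inputs. We orient $S$ by
$ds\wedge dt$ on the ends, with $s$ increasing toward the output. Let
$\tau\colon S\to S^1_k$ be a smooth map. Let $\theta$ be a one-form
supported in
\[
  \Omega=\tau^{-1}\big((-1/4,1/4)\big).
\]
Consider the Floer equation on $S$ for the Hamiltonian-valued form
$K_\tau\,d\tau+F\theta$. On each end this form is required to equal
$G_t\,dt$ for some Hamiltonian $G$.

The first summand has zero curvature, being pulled back from a circle,
and it vanishes on $\Omega$. Hence the curvature of the sum is
$F\,d\theta$. For a solution $u$, the energy identity (cf.\
\cite[Sect.\ 8.1]{MS}) reads
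\[
  \CA(\text{output})-\sum\CA(\text{inputs})=E(u)+\int_SF(u)\,d\theta .
\]
When $d\theta\geq0$, we thus obtain an operation on filtered
cohomology, and gluing corresponds to composition. The small
perturbations needed for transversality are absorbed by the direct
limit in the definition of $\HF^I$.

The forms $\theta$ with $d\theta\geq0$ and with prescribed behavior on
the ends make up a convex set. Therefore, \emph{for given $S$ and
  $\tau$, the operation depends only on the behavior of $\theta$ on
  the ends}.

Suppose that $\Omega$ is connected, and that the integral of $\theta$
over the output circle is the sum of its integrals over the input
circles. Then $\theta$ can be chosen closed. Indeed, for any choice,
$d\theta$ is compactly supported in $\Omega$ and has integral zero,
and so it has a compactly supported primitive in $\Omega$.

\begin{Lemma}[Squaring]
  \label{lem:square}
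  Let $I=(a,a+w]$ and $\xi\in\HF^{(a,a+2w]}(K)$. If
  $\kappa_F(\xi|_I)=0$, then $\kappa_{2F}(\xi*\xi)=0$ in
  $\HF^{2I}\big((K^{\nat2})_{2F}\big)$.
\end{Lemma}

\begin{proof}
  Let $S$ be the branched covering from Section \ref{sec:pants} and
  let $\tau$ be its projection to $S^1_k$. The set $\Omega$ is a
  double covering of a strip with one branch point, and hence is
  connected. It meets each input end in the strip around $t=0$. It
  meets the output end in two strips, around $t=0$ and around $t=k$.

  Choose a closed form $\theta$ which equals $\rho\,dt$ on both
  inputs, equals $2\rho\,dt$ on the first output strip, and vanishes
  on the second. It defines a product
  \[
    \star\colon\HF^{(a,a+2w]}(K_F)\otimes\HF^{(a,a+2w]}(K_F)\to
    \HF^{2I}\big((K^{\nat2})_{2F}\big).
  \]
  The map $\kappa_F$ is given by the form $\chi(s)\rho(t)\,dt$ on the
  cylinder, where $\chi$ increases from $0$ to $1$. After gluing, both
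  sides of the identity
  \[
    \kappa_{2F}(\xi*\xi)=\kappa_F(\xi)\star\kappa_F(\xi)
  \]
  are given by forms on $(S,\tau)$ with $d\theta\geq0$ which vanish on
  the inputs and agree on the output. The identity follows.

  By the hypothesis and \eqref{eq:les}, the class $\kappa_F(\xi)$ is
  represented by a cochain of action greater than $a+w$. Its
  $\star$-square then has action greater than $2a+2w$, and so vanishes
  in the window $2I$.
\end{proof}

The next lemma is a form of the interleaving argument from \cite{KS}.

\begin{Lemma}[Removal]
  \label{lem:remove}
  Let $F\geq0$ be supported in a displaceable open set $U$, and let
  $C\geq C_U$. If $\xi\in\HF^I(K)$ and $\kappa_F(\xi)=0$, then
  $\xi|_{I-C}=0$.
\end{Lemma}

\begin{proof}
  By \eqref{eq:capacity}, the unit is represented by a class
  $v\in\HF^{(-C,\infty)}(-F)$. Let $S$ be the cylinder
  $\R\times S^1_k$ with an extra input puncture at $(0,0)$, and let
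  $\tau=t$. Then $\Omega$ is a punctured strip. A closed form $\theta$
  gives an operation
  \[
    \mu\colon\HF^I(K_F)\otimes\HF^{(-C,\infty)}(-F)\to\HF^{I-C}(K).
  \]

  The composition $\mu(\kappa_F(\xi),v)$ is given by a form with
  $d\theta\geq0$ which vanishes at both ends of the cylinder. We may
  replace it by a form supported near the extra puncture, where it
  defines the continuation from $-F$ to $0$. Hence
  $\mu(\kappa_F(\xi),v)$ is the product of $\xi$ with the image of $v$
  in $\HF^{(-C,\infty)}(0)$.

  The latter group embeds into $\HQ(M)$, and so the image of $v$ is
  the unit. Multiplication by the unit is the natural map. Therefore,
  $\xi|_{I-C}=\mu(\kappa_F(\xi),v)=0$.
\end{proof}

Note that $C_U$ is independent of $K$, of its period and of the size
of $F$. In the last lemma, the point is that $r$ is independent of the
covering.

\begin{Lemma}[Localization]
  \label{lem:local}
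  Suppose that $K$ has finitely many orbits, and let $I$ be a bounded
  window. Then there exists $r>0$ with the following property. For
  every finite covering $\tM$ with $\beta_{\min}(\tK)\geq|I|$, there
  are functions $F_1,\ldots,F_m\geq0$ on $\tM$, each supported in an
  open ball of radius $r$, such that
  \[
    \HF^I(\tK)=\ker\kappa_{F_1}+\cdots+\ker\kappa_{F_m}.
  \]
\end{Lemma}

\begin{proof}
  Moving $I$ slightly upward does not change $\HF^I(\tK)$, and
  $\kappa_F$ commutes with the natural maps. Thus we may assume that
  the end points of $I$ are outside the action spectrum.

  Fix a small non-degenerate perturbation $K'<K$ as in Section
  \ref{sec:local} and a regular almost complex structure on $M$. Lift
  both to $\tM$. Then $\mathcal C=\CF^I(\tK')$ computes
  $\HF^I(\tK)$. All constants below depend only on $I$ and on the data
  on $M$.

  \smallskip\noindent\emph{Step 1: Cocycles of bounded diameter.} We
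  claim that, for some constant $r_0$, the cohomology of $\mathcal C$
  is spanned by cocycles each of which involves only orbits lying in
  one ball of radius $r_0$.

  Let $s_1<\cdots<s_N$ be the critical values of $K$ in $I$. They give
  a filtration
  $\mathcal C=\mathcal C^1\supset\cdots\supset\mathcal C^{N+1}=0$. The
  quotient $\mathcal G^l=\mathcal C^l/\mathcal C^{l+1}$ is the direct
  sum of the local complexes of the capped orbits of $\tK$ with action
  $s_l$.

  Take a cocycle $z$ of one local complex in $\mathcal G^l$. Suppose
  that $z$ has been corrected by terms in $\mathcal C^{l+1}$ so that
  $dz\in\mathcal C^{l'}$, where $l'>l$. The class of $dz$ in
  $\mathrm H(\mathcal G^{l'})$ is the image of
  $[z]\in\mathrm H(\mathcal C/\mathcal C^{l'})$ under the connecting
  map. It vanishes by \eqref{eq:ses}. Hence the component of $dz$ in
  $\mathcal G^{l'}$ has a primitive, which can be chosen in those
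  local complexes where this component is non-zero. Adding the
  primitive to $z$, we achieve $dz\in\mathcal C^{l'+1}$.

  After at most $N$ corrections, $z$ is a cocycle in $\mathcal C$. The
  cocycles so obtained span $\mathrm H(\mathcal C)$, because their
  leading terms span all the groups $\mathrm H(\mathcal G^l)$.

  The differential of $\mathcal C$ counts lifts of finitely many
  trajectories in $M$. The diameters of these lifts are bounded
  independently of the covering, and so are the diameters of the
  supports of the local complexes. Thus each correction enlarges the
  support of $z$ by a bounded amount. This proves the claim.

  \smallskip\noindent\emph{Step 2: A drift estimate.} Let $F\geq0$ be
  any smooth function on $\tM$. Choose a non-degenerate $K''$ with
  $\tK'+\rho F<K''<\tK+\rho F$. We compute $\kappa_F$ using the
  homotopy $\tK'+\chi(s)(K''-\tK')$, where $\chi$ increases from $0$
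  to $1$ on $[0,1]$. The almost complex structure is the lifted one
  for $s\leq0$ and is close to it everywhere.

  Suppose that $u$ is a continuation trajectory from $\bx$ to $\by$,
  with both actions in $I$. Then
  \begin{equation}
    \label{eq:gain}
    |I|>\CA(\by)-\CA(\bx)\geq
    E(u)+\iint\chi'(s)\rho(t)F(u)\,ds\,dt .
  \end{equation}
  In particular, $E(u)=\int e(s)\,ds<|I|$, where
  $e(s)=\int|\partial_su|^2\,dt$.

  Equip the space of loops in $\tM$ with the metric
  \[
    D(x_1,x_2)=\int_{S^1_k}\dist\big(x_1(t),x_2(t)\big)\,dt .
  \]
  The path $s\mapsto u(s,\cdot)$ has speed at most $C_0\sqrt{e(s)}$
  for some constant $C_0$. We claim that there is a constant $R$,
  independent also of $F$, such that
  \begin{equation}
    \label{eq:drift}
    D\big(u(s,\cdot),x\big)\leq R\quad\text{for all } s\leq1 .
  \end{equation}

  There is $\delta>0$ such that distinct orbits of $\tK'$ are at least
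  $3\delta$ apart. Indeed, either they project to distinct members of
  a finite set of loops in $M$, or they are distinct lifts of one
  loop. By the Arzel\`a--Ascoli theorem, a contractible loop $\gamma$
  in $M$ with small $\|\dot\gamma-X_{K'}(\gamma)\|_{L^2}$ is uniformly
  close to an orbit of $K'$. The same then holds in $\tM$, with the
  same constants. Hence there is $\epsilon>0$ such that
  $e(s)\geq\epsilon$ whenever $s\leq0$ and $u(s,\cdot)$ lies outside
  the $\delta$-balls around the orbits of $\tK'$.

  For such $s$, the speed is at most $C_0e(s)/\sqrt\epsilon$. Thus the
  part of the path with $s\leq0$ lying outside these balls has length
  at most $L=C_0|I|/\sqrt\epsilon$. A passage between two different
  balls takes length at least $\delta$, and so at most $L/\delta+1$
  balls are visited. Each has diameter at most $2\delta$. Consequently,
  $D(u(s,\cdot),x)\leq3L+2\delta$ for $s\leq0$. Finally, the length of
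  the path over $[0,1]$ is at most $C_0\sqrt{|I|}$. This proves
  \eqref{eq:drift}.

  \smallskip\noindent\emph{Step 3: Raising the action.} Set
  $r_1=r_0+R\max\rho+|I|+1$ and $r=r_1+1$. Let $z$ be a cocycle whose
  orbits lie in the ball $B(p,r_0)$. Choose $F\geq0$ supported in
  $B(p,r)$ and equal to $r_1$ on $B(p,r_1)$. Then
  $F\geq r_1-\dist(\cdot,p)$ everywhere.

  If a trajectory $u$ as in Step 2 starts at an orbit entering $z$,
  then, by \eqref{eq:drift},
  \[
    \iint\chi'(s)\rho(t)F(u)\,ds\,dt\geq r_1-r_0-R\max\rho=|I|+1 .
  \]
  This contradicts \eqref{eq:gain}. Hence there are no such
  trajectories, and $\kappa_F[z]=0$. It remains to apply this to a
  finite spanning set of cocycles from Step 1.
\end{proof}

\section{Proof of Theorem \ref{thm:key} and further remarks}

\subsection{Proof of Theorem \ref{thm:key}}
\label{sec:proof}
Assume that (i) and (ii) hold for some $w_0>0$. After a time
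reparametrization, we have $H_t\equiv0$ for $|t|\leq1/4$. Throughout
the proof, $k$ and $j$ are powers of two. We proceed in three steps.

\medskip\noindent\emph{Step 1: The choice of the period and of the
  covering.} By \eqref{eq:spectral}, the sequence
$\cf(H^{\nat k})/k$ is non-decreasing and bounded. Let $\zeta$ be its
limit. Fix $k$ so large that $\cf(H^{\nat k})/k>\zeta-w_0/2$, and set
\[
  K=H^{\nat k}\quad\text{and}\quad w=kw_0/2 .
\]
Then we can choose $a<\cf(K)$ so that
\begin{equation}
  \label{eq:choice}
  a+w>k\zeta .
\end{equation}
Let $I=(a,a+w]$ and $I^+=(a,a+2w]$. Pick a class
$u_1\in\HF^{(a,\infty)}(K)$ representing the unit, and set
$u_{2j}=u_j*u_j$. Then
\[
  u_j\in\HF^{(ja,\infty)}\big(K^{\nat j}\big)
\]
represents the unit for every $j$.

Let $r$ be given by Lemma \ref{lem:local} for $K$ and $I$. Only now do
we fix a finite covering $\pi\colon\tM\to M$ in which all balls of
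radius $r$ are displaceable. By (i), the lemma applies to this
covering. It yields functions $F_1,\ldots,F_m$ supported in
displaceable open sets. These functions are fixed from now on.

\medskip\noindent\emph{Step 2: Doubling.} We claim that for every $j$
there is a decomposition
\begin{equation}
  \label{eq:decomp}
  \pi^*u_j|_{jI}=\xi_1+\cdots+\xi_m
  \ \text{ in }\HF^{jI}\big(\tK^{\nat j}\big),
  \quad\text{where }\kappa_{jF_\nu}(\xi_\nu)=0 .
\end{equation}
For $j=1$ this is Lemma \ref{lem:local}. Suppose that it holds for
$j$.

Since $|jI^+|=jkw_0$, condition (i) and \eqref{eq:ses} show that the
map
\[
  \HF^{jI^+}\big(\tK^{\nat j}\big)\to\HF^{jI}\big(\tK^{\nat j}\big)
\]
is onto. Choose preimages $\xi^+_\nu$ of $\xi_\nu$ for $\nu\geq2$, and
define $\xi_1^+$ by
\[
  \pi^*u_j|_{jI^+}=\xi_1^++\cdots+\xi_m^+ .
\]
Then $\xi_1^+$ is a preimage of $\xi_1$.

The product of two classes in the window $jI^+$ lies in the window
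$2jI$, which has length $jkw_0$. By (ii) and \eqref{eq:comm}, this
product is commutative. The cross terms therefore cancel in pairs, and
\[
  \pi^*u_{2j}|_{2jI}=\xi_1^+*\xi_1^++\cdots+\xi_m^+*\xi_m^+ .
\]
Lemma \ref{lem:square}, applied to $\tK^{\nat j}$, $jF_\nu$ and $jI$,
gives $\kappa_{2jF_\nu}(\xi_\nu^+*\xi_\nu^+)=0$. This proves
\eqref{eq:decomp} for $2j$.

\medskip\noindent\emph{Step 3: Back to $M$.} The support of $jF_\nu$
does not depend on $j$. Hence, by \eqref{eq:decomp} and Lemma
\ref{lem:remove}, there is a constant $C$, independent of $j$, such
that
\[
  \pi^*u_j|_{J}=0,\quad\text{where } J=jI-C .
\]

The map $\pi^*\colon\HF^J(K^{\nat j})\to\HF^J(\tK^{\nat j})$ is
injective. Indeed, in a window containing one critical value, $\pi^*$
embeds each local cohomology group diagonally into the sum of its
copies. Condition (i) holds both for $\tM$ and for the trivial
covering. Thus the sequences \eqref{eq:ses} within $J$ are exact for
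both Hamiltonians, and injectivity follows by induction on the number
of critical values.

We conclude that $u_j|_J=0$. By \eqref{eq:les}, the image of $u_j$ in
$\HF^{(ja-C,\infty)}(K^{\nat j})$ comes from
$\HF^{(j(a+w)-C,\infty)}(K^{\nat j})$. Since $u_j$ represents the
unit,
\[
  \cf\big(H^{\nat jk}\big)\geq j(a+w)-C .
\]
Dividing by $j$ and letting $j\to\infty$, we obtain $k\zeta\geq
a+w$. This contradicts \eqref{eq:choice}. \qed

\subsection{Proof of Proposition \ref{prop:double}}
\label{sec:double}
Write $J=2I$ and set $I'=I-\lambda_0/2$. We will prove the Smith-type
inequality
\begin{equation}
  \label{eq:smith}
  \dim\HF^{J}\big(K^{\nat2}\big)^{\iota}\geq
  \dim\HF^I(K)+\dim\HF^{I'}(K),
\end{equation}
where the superscript $\iota$ denotes the invariant part. It is a
version of the inequalities in \cite{Se,Sh,ShZ}, and we obtain it from
the computation in \cite[Sect.\ 5.1]{CGG}.

Let us first deduce the proposition. The capped orbits of $K^{\nat2}$
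are $\bx^2$ and $\qq\bx^2$, where $\bx$ ranges over the capped orbits
of $K$. Thus, by \eqref{eq:persist},
\[
  n^{J}\big(K^{\nat2}\big)=n^I(K)+n^{I'}(K).
\]
When $|I|\leq\beta_{\min}(K)$, the right-hand side of \eqref{eq:smith}
is therefore $n^J(K^{\nat2})$. Comparing with \eqref{eq:morse}, we see
that $\HF^J(K^{\nat2})$ has dimension $n^J(K^{\nat2})$ and coincides
with its invariant part, as required.

To prove \eqref{eq:smith}, move $I$ slightly upward so that the end
points of all three windows are outside the respective spectra.
Replace $K$ by a small perturbation such that $K^{\nat2}$ is
non-degenerate and the capped orbits of $K$ have distinct
actions. Neither side of \eqref{eq:smith} changes. An orbit of
$K^{\nat2}$ which is $k$-periodic is close to an orbit of the original
Hamiltonian, and hence is contractible as a $k$-periodic loop. So the
capped orbits of $K^{\nat2}$ are now the \emph{iterated} ones, $\bx^2$
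and $\qq\bx^2$, together with pairs $\{\by,\by'\}$ with
$\by\neq\by'$.

By \cite{UZ} (see also \cite[Sect.\ 4]{CGG}), the complex $\CF(K)$ has
a basis $\{\alpha_i,\eta_l,\gamma_l\}$ over $\F_2((\qq))$ with
$d\alpha_i=0$ and $d\eta_l=\gamma_l$, whose lowest-action terms run,
up to recapping, exactly once over the orbits of $K$. Set
\[
  \hat\alpha_i=\wp(\alpha_i\otimes\alpha_i),\quad
  \hat\eta_l=\wp(\hh\,\eta_l\otimes\eta_l+\eta_l\otimes\gamma_l),\quad
  \hat\gamma_l=\wp(\gamma_l\otimes\gamma_l).
\]
By (E2), $d_{\eq}\hat\alpha_i=0$ and
$d_{\eq}\hat\eta_l=\hat\gamma_l$. By (E3), the lowest-action term of
each of these cochains is, up to a power of $\hh$, the second iterate
of the lowest-action term of the corresponding basis vector.

Let $\mathcal D$ be the space $\CF^J(K^{\nat2})$ with the differential
$d_{\eq}|_{\hh=1}$. Evaluate the above cochains at $\hh=1$, multiply
them by all powers $\qq^p$, and keep those with action in $J$. They
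span a subcomplex $\mathcal Z\subset\mathcal D$. Their lowest-action
terms are exactly the iterated capped orbits with action in $J$, each
occurring once. Separating even and odd $p$, we obtain an isomorphism
of ungraded complexes
\[
  \mathcal Z\cong\CF^I(K)\oplus\CF^{I'}(K).
\]

The quotient $\mathcal D/\mathcal Z$ has a basis formed by the pairs
$\{\by,\by'\}$. By (E1), the action-preserving part of its
differential sends both $\by$ and $\by'$ to $\by+\by'$. Hence the
quotient is acyclic, and $\dim\mathrm H(\mathcal D)$ equals the
right-hand side of \eqref{eq:smith}.

Finally, let $W$ be the cohomology of $\CF^J(K^{\nat2})[\hh]$ with
respect to $d_{\eq}$. This is a finitely generated graded
$\F_2[\hh]$-module, and so its torsion is annihilated by a power of
$\hh$. Therefore,
\[
  \dim\mathrm H(\mathcal D)=\operatorname{rk}W\leq\dim W/\hh W .
\]
Setting $\hh=0$ embeds $W/\hh W$ into $\HF^J(K^{\nat2})$. If
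$z_0+\hh z_1+\cdots$ is an equivariant cocycle, then $d_1z_0=dz_1$,
and so $[z_0]$ is $\iota$-invariant by (E1). This proves
\eqref{eq:smith}. \qed

\subsection{The scope of the method}
\label{sec:scope}
Displaceability enters the proof only through \eqref{eq:capacity}. In
Step 3 of Section \ref{sec:proof} it would be enough to know that
$\cf(-jF)=o(j)$. Thus the argument gives a necessary condition on an
\emph{arbitrary} closed monotone manifold. Namely, if
$|\PP_{2^i}(\varphi)|$ is bounded for some $\varphi$, then there is
$r>0$ such that every finite covering carries a function $F\geq0$,
supported in a ball of radius $r$, with
\[
  \lim_{i\to\infty}2^{-i}\cf(-2^iF)<0 .
\]

This condition is automatically satisfied when $\pi_1(M)$ is
finite. Hence our method does not decide whether the bound on $\beta$
can be dropped from Theorem \ref{thm:old} for all closed monotone
manifolds, and we leave this question open. Nor does it cover all
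products $P\times X$ with $P$ symplectically aspherical, since the
universal covering of $P$ may contain non-displaceable compact sets.

Monotonicity was used for the foundations of the theory, including
(E1)--(E3), and for the discreteness of the action spectrum. No index
estimates were needed. We therefore expect Theorem \ref{thm:main} to
hold without monotonicity, using the framework of \cite{BX:found}, but
we have not proved this.

\end{document}
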